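\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Th}{\boldsymbol{\Theta}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\trans}{\mathrm{t}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
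\numberwithin{equation}{section}

\title[A Sturm Bound for Theta Series on Polyhedra]{A Sturm Bound for Theta Series\\ of Arbitrary Signature on Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the series $\sum\chi(\ell)f(\ell)q^{P(\ell)}$, summed over the lattice points of a rational polyhedron, where $\chi$ is periodic, $f$ is a polynomial and $P$ is a quadratic polynomial. We prove that a non-zero linear combination of such series of height at most $N$ vanishes to order at most $N^C$, where $C$ depends only on the number of variables and the degree of $f$. No modularity is assumed, and the signature and the faces are arbitrary. Thus every identity between indefinite theta series, false theta series, Appell--Lerch sums and multiple divisor sums follows from polynomially many coefficients. We also obtain a finite criterion which is necessary and sufficient for such a series to be a modular form.
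\end{abstract}

\maketitle

\section{Introduction}

An identity between classical theta series can be proved by comparing a few coefficients. If $Q$ is a positive definite integral quadratic form and $f$ is a spherical polynomial, then
\[\sum_{\ell\in\Z^n}f(\ell)\,q^{Q(\ell)}\qquad(q=e^{2\pi i\tau},\ \tau\in\HH)\]
is a modular form. A non-zero modular form of weight $k$ on $\Gamma_0(N)$ vanishes at $q=0$ to order at most $\frac k{12}[\SL_2(\Z):\Gamma_0(N)]$, a number known as the Sturm bound (see \cite{sturm}). For instance, Jacobi's identity
\[\Bigl(\sum_{\ell\in\Z}q^{\ell^2}\Bigr)^4-\Bigl(\sum_{\ell\in\Z}(-1)^\ell q^{\ell^2}\Bigr)^4=16q\Bigl(\sum_{\ell\geq0}q^{\ell^2+\ell}\Bigr)^4\]
is an equation in weight 2 and level 4, so it follows from the coefficients of $q^0$ and $q^1$.

If $Q$ is indefinite, one restricts the summation to a cone, and modularity is usually lost. For signature $(n-1,1)$ such series were studied by G\"ottsche and Zagier \cite{GZ} and by Zwegers \cite{zwegers}, who found their non-holomorphic modular completions. Roehrig and Zwegers \cite{RZ} included polynomials, and gave a sufficient condition, in terms of automorphisms of $Q$, for a sum of these series to be modular. Completions for suitable cones in other signatures were constructed in \cite{ABMP,nazaroglu,FK}, and completions of false theta series in \cite{BN}. To prove an identity with these tools, one computes the completions, shows that the non-holomorphic terms cancel, and then applies the Sturm bound to the remaining modular form (see \cite{BB} for a recent instance). This has to be done case by case, and it needs a completion to be known.

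Without a completion, the series can still be a holomorphic quantum modular form in the sense of Zagier: its transformation law involves functions which continue across the real axis (see \cite{GaZ,GW}). Murakami \cite{murakami} proved laws of this kind for positive definite forms of any rank and for signature $(n-1,1)$. These laws do not come with a valence formula. Craig \cite{craig} recently obtained Sturm bounds for quasimodular forms of level one by an arithmetic method, and raised the prospect of such bounds for $q$-series which are not modular at all.

In this paper we prove a Sturm bound of polynomial size for all theta series on rational polyhedra. The quadratic form may have any signature, the polyhedron may have isotropic edges and degenerate faces, and any number of series of different ranks and weights may be combined. As a consequence we obtain a necessary and sufficient criterion for modularity, which applies in particular to the series of \cite{RZ} with rational walls. The proof uses a transformation law of the same shape as Murakami's, which we establish in full generality and with uniform estimates. We show that a series which vanishes to very high order behaves like a modular form up to an exponentially small error. We then iterate along continued fractions, as Hardy and Littlewood \cite{HL} did for theta sums, and find that the series is too small near the real axis to have integer coefficients.

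\section{Definitions and statement of the main results}

We write $\e(x):=e^{2\pi ix}$, and $\ord F$ for the smallest exponent which occurs in a $q$-series $F$. The height of a rational number is the larger of the absolute values of its numerator and denominator. The height of a vector, matrix or polynomial is the largest height of its entries or coefficients. Throughout, $N\geq2$ is an integer.

\begin{definition}\label{defpoly}
A \emph{polyhedral theta series} of rank $n$, degree at most $d$ and height at most $N$ is a series
\[\sum_{\ell\in\Pi\cap\Z^n}\chi(\ell)\,f(\ell)\,q^{P(\ell)}\]
with the following data:
\begin{itemize}
\item $\Pi\subset\R^n$ is defined by inequalities $a\cdot x\geq b$, with $a\in\Z^n$ and $b\in\Z$ of height at most $N$;
\item $P\in\Z[x_1,\dots,x_n]$ has degree at most 2 and height at most $N$, and for each $X$ only finitely many $\ell\in\Pi\cap\Z^n$ satisfy $P(\ell)\leq X$;
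\item $\chi:\Z^n\longrightarrow\C$ is periodic modulo $p\Z^n$ for some $1\leq p\leq N$;
\item $f\in\C[x_1,\dots,x_n]$ has degree at most $d$.
\end{itemize}
We denote the complex span of all these series by $\TT(n,d,N)$.
\end{definition}

\begin{remark}
Series of smaller rank are included, by requiring some coordinates to vanish. Strict inequalities are included as well, and rational exponents are removed by rescaling $\tau$. Products and derivatives of polyhedral theta series are again polyhedral. The series
\[\sum_{\ell\in\Z^n}\bigl\{\sgn B(c_1,\ell)-\sgn B(c_2,\ell)\bigr\}\,\chi(\ell)\,f(\ell)\,q^{Q(\ell)}\]
of \cite{RZ}, where $B$ is the bilinear form of $Q$, are sums of polyhedral theta series if $c_1$ and $c_2$ are multiples of rational vectors.
\end{remark}

\begin{theorem}\label{theo1}
There is an effectively computable constant $C=C(n,d)$ such that
\[\ord F\leq N^C\]
for all $N\geq2$ and all non-zero $F\in\TT(n,d,N)$.
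\end{theorem}

\begin{remark}
(a) There is no condition on the number of series which make up $F$, or on the values of $\chi$ and the coefficients of $f$.\\
(b) A power of $N$ is the correct order of magnitude, and the exponent has to grow with $n$ (Example \ref{exlower}). The exponent given by the proof is very large, and we have not computed it.\\
(c) Unlike Sturm's theorem, Theorem \ref{theo1} concerns only equalities and says nothing about congruences.
\end{remark}

Let $\Mp_2(\Z)$ be the metaplectic double cover of $\SL_2(\Z)$, with its usual generators $S$ and $T$, and let $\theta(\tau):=\sum_{\ell\in\Z}q^{\ell^2}$. For $4\mid L$ we regard $\Gamma(L)$ and $\Gamma_1(L)$ as subgroups of $\Mp_2(\Z)$ through $\gamma\mapsto(\gamma,\theta(\gamma\tau)/\theta(\tau))$. We call a function \emph{modular of weight} $k\in\frac12\Z$ if it is a weakly holomorphic modular form of weight $k$ on some subgroup of finite index in $\Mp_2(\Z)$, not necessarily a congruence subgroup.

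\begin{theorem}\label{theo2}
Let $F\neq0$ be a sum of at most $t$ series as in Definition \ref{defpoly}, each of whose polyhedra is given by at most $t$ inequalities. From the polyhedra, the quadratic polynomials and the periods one can compute an integer $L\leq N^{C(n,d,t)}$, divisible by 4, with the following property. If $q^{\kappa}F$ is modular of weight $k$ for some $\kappa\in\Q$, then $k\leq2n+d$ and $q^\kappa F$ is a holomorphic modular form on $\Gamma(L)$.
\end{theorem}

Together the two theorems reduce the question of modularity to a system of linear equations of polynomial size.

\begin{corollary}\label{cor1}
Let $F$ and $L$ be as in Theorem \ref{theo2}. There is an effectively computable constant $C=C(n,d,t)$ such that $F$ is modular if and only if
\[\ord(F-g)>N^C\]
for some $k\in\frac12\Z$ with $0\leq k\leq2n+d$ and some $g\in M_k(\Gamma_1(L))$. In that case $F=g$.
\end{corollary}

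\section{Proof of Theorems \ref{theo1} and \ref{theo2}, and Corollary \ref{cor1}}

We first reduce to sums over orthants (Lemmas \ref{lemlaurent} and \ref{lemreduce}) and determine how these transform (Lemmas \ref{lemorthant} and \ref{lemtrans}). We then show that the transformation preserves the smallness of initial coefficients (Lemmas \ref{lemsep} and \ref{lemsmall}), and deduce the bound (Lemmas \ref{lemmain} and \ref{lemshift}).

The letter $C$ denotes effective positive constants which depend only on $n$ and $d$ (and on $t$ where it occurs), and which may change from line to line. Inequalities between vectors are meant componentwise. We often use that a solvable linear system of bounded size and height at most $N^C$ has a solution of height at most $N^C$, by Cramer's rule.

\begin{definition}
A \emph{basic datum} of rank $r\geq0$ is a triple $(A,\eta,s)$. Here $A$ is an invertible even symmetric integral $r\times r$ matrix such that $Q(x):=\frac12x^\trans Ax\geq0$ for all $x\geq0$, and $\eta\in\Z_{>0}^r$, $s\in\{\pm1\}^r$. Let $O_s$ be the orthant given by $x_j>0$ if $s_j=1$ and by $x_j\geq0$ if $s_j=-1$. For $\lambda\in A^{-1}\Z^r/\Z^r$, $\re u>0$ and $\im\tau\geq0$ we set
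\[\vartheta_\lambda(u;\tau):=\sum_{\ell\in(\lambda+\Z^r)\cap O_s}e^{-u\,\eta\cdot\ell}\,q^{Q(\ell)}.\]
For $r=0$ this is the constant 1. We write $B(x,y):=x^\trans Ay$.
\end{definition}

\begin{lemma}\label{lemlaurent}
For a basic datum of rank $r\leq n$ and height at most $N$, and for $\tau\in\HH$, the function $\vartheta_\lambda$ is meromorphic near $u=0$, with an expansion
\[\vartheta_\lambda(u;\tau)=\sum_{l\geq-r}\vartheta_{\lambda,l}(\tau)\,u^l,\qquad\vartheta_{\lambda,l}(\tau)=\sum_{m\geq0}a_l(m)\,q^m.\]
For $l\leq n+d$ the exponents $m$ and the coefficients $a_l(m)$ are rational with a common denominator at most $N^C$, and $|a_l(m)|\leq N^C(1+m)^C$.
\end{lemma}

\begin{proof}
A vector $x\geq0$ with $Q(x)=0$ is a minimum of $Q$ on the orthant. So for $x\geq0$ we have $Q(x)=0$ if and only if $x_j(Ax)_j=0$ for all $j$. Cut the orthant by the hyperplanes $(Ax)_j=0$. On each relatively open cell $Q$ is then either zero or positive. Passing to a barycentric subdivision, we write $O_s$ as a disjoint union of at most $C$ relatively open simplicial cones. Each has integral generators $b_1,\dots,b_k$ of height at most $N^C$, ordered such that $Q$ vanishes on the span of $b_1,\dots,b_h$ and is positive on the non-zero points of the closed cone generated by $b_{h+1},\dots,b_k$.

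The points of $\lambda+\Z^r$ in such a cone are the $\ell=\sum x_jb_j$ with $x\in\xi+\Z_{\geq0}^k$. Here $\xi$ runs through at most $N^C$ vectors in $(0,1]^k$, with a common denominator at most $N^C$. With $p:=\sum_{j>h}x_jb_j$ we have
\[Q(\ell)=Q(p)+\sum_{j\leq h}x_jB(b_j,p).\]
The minimum of $Q(p)$ on the simplex $\sum_{j>h}x_j=1$ is positive and is determined by a linear system (Lagrange's conditions on a face), so it is at least $N^{-C}$. For $j\leq h$ the integers $B(b_j,b_{j'})$ are non-negative, because $Q(b_j+\varepsilon b_{j'})\geq0$ for $\varepsilon>0$. If they vanish for all $j'$, the sum over $x_j$ splits off as the factor
\[\frac{e^{-u\xi_j\eta\cdot b_j}}{1-e^{-u\,\eta\cdot b_j}}.\]
Otherwise $B(b_j,p)\geq N^{-C}$. Hence all variables which do not split off satisfy $x_j\leq N^CQ(\ell)$. The sum over these variables therefore converges for $|u|<N^{-C}\im\tau$, and it has at most $N^C(1+m)^C$ terms with $Q(\ell)=m$. Expanding in $u$ gives all assertions.
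\end{proof}

\begin{lemma}\label{lemreduce}
There is a finite product $D(q)$ of factors $1-q^j$ $(j\geq1)$ such that for every $F\in\TT(n,d,N)$ the series $DF$ is a linear combination of series $q^\kappa\vartheta_{\lambda,l}$. Here $l\leq n+d$, the basic data have rank at most $n$, and both $\kappa\in\Q$ and the basic data have height at most $N^C$. For $F$ as in Theorem \ref{theo2}, the matrices $A$ can be taken from a list of at most $C$ matrices, which depends only on the polyhedra, the quadratic polynomials and the periods.
\end{lemma}

\begin{proof}
Consider one series as in Definition \ref{defpoly}. Splitting according to $x_j\geq0$ or $x_j\leq-1$, we may assume that $\Pi$ contains no line. The closed cone over $\Pi\times\{1\}$ is then pointed and is generated by integral vectors of height at most $N^C$. We triangulate it with these generators. The lattice points of each relatively open simplicial cone are obtained from those of a fundamental parallelepiped by adding non-negative integer combinations of the generators. Keeping the points with last coordinate 1, we split $\Pi\cap\Z^n$ into finitely many sets
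\[a+\Z_{\geq0}b_1+\dots+\Z_{\geq0}b_r,\]
with $a$ and the linearly independent $b_j$ of height at most $N^C$. After replacing $b_j$ by $pb_j$ and splitting further, $\chi$ is constant on each set. The number of tuples $(b_1,\dots,b_r)$ is bounded in terms of $n$ and the number of inequalities.

So we may assume that $\Pi=\R_{\geq0}^r$ and $\chi=1$. Let $A$ be the Hessian of $P$, an even matrix. For each singular principal submatrix of $A$, fix a non-zero integral vector of height at most $N^C$ in its kernel, and extend it by zeros. Consider the $\eta\in\{1,\dots,d+2^n+1\}^r$ which are orthogonal to none of these vectors. No non-zero polynomial of degree at most $d$ vanishes at all these $\eta$. Hence $f$ is a linear combination of the powers $(\eta\cdot x)^l$ with $l\leq d$, and it suffices to treat the coefficients of $u^0,\dots,u^d$ in
\[Z:=\sum_{x\in\Z_{\geq0}^r}e^{-u\,\eta\cdot x}\,q^{P(x)}\qquad(u>0).\]

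Assuming only that $P$ is bounded below on $\Z_{\geq0}^r$, we show by induction on $r$ that $Z$ is a finite sum of terms
\begin{equation}\label{terms}
\pm\,e^{-au}q^\kappa\,\vartheta_\lambda(u;\tau)\prod_j\bigl(1-e^{-a_ju}q^{\kappa_j}\bigr)^{-1}.
\end{equation}
Here the product has at most $r$ factors, $a_j\neq0$ and $\kappa_j$ are integers, all heights are at most $N^C$, and $\vartheta_\lambda$ belongs to a principal submatrix of $A$. This is clear for $r=0$.

Suppose that $b\in\Z^r$ has height at most $N^C$ and that $P$ is also bounded below on $b+\Z_{\geq0}^r$. Let $Z_b$ be the sum over this translate. Removing the intersection of $\Z_{\geq0}^r$ and $b+\Z_{\geq0}^r$ from either set leaves finitely many translated coordinate orthants of dimension $r-1$. So the induction hypothesis applies to $Z-Z_b$. There are two cases.

If $A$ is singular, let $b$ be the chosen vector in its kernel. Then $P(x+b)=P(x)+\kappa_1$ for some $\kappa_1\in\Z$, so $Z-Z_b=(1-e^{-u\,\eta\cdot b}q^{\kappa_1})Z$.

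If $A$ is invertible, write $P(x)=Q(x+\lambda)+\kappa$ with $\lambda\in A^{-1}\Z^r$. Since $P$ is bounded below, $Q\geq0$ on the orthant. With $b_j:=\lceil-\lambda_j\rceil$ we have $P\geq\kappa$ on $b+\Z_{\geq0}^r$, and $Z_b=e^{u\,\eta\cdot\lambda}q^\kappa\vartheta_\lambda(u;\tau)$ for the closed orthant.

This proves the claim. The product in \eqref{terms} has a pole of order at most $n$ at $u=0$. Its Laurent coefficients up to order $n+d$ become Laurent polynomials in $q$, with exponents of height at most $N^C$, after multiplication by a suitable $D=\prod_{j\leq N^C}(1-q^j)^C$. Comparing coefficients of $u^l$ finishes the proof.
\end{proof}

In particular, polyhedral theta series converge on $\HH$.

For the transformation law we need to evaluate a Gaussian integral over an orthant. For the moment let $A$ be any real symmetric $r\times r$ matrix. For $J\subset\{1,\dots,r\}$ we denote the complement by $K$, and the corresponding blocks of $A$ by $A_J$, $A_{JK}$, $A_{KJ}$ and $A_K$. We call $J$ \emph{regular} if $A_J$ is invertible; this includes $J=\emptyset$. For regular $J$ and $z\in\C^r$ we set
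\[x^J(z):=A_J^{-1}z_J,\qquad y^J(z):=z_K-A_{KJ}A_J^{-1}z_J,\qquad A^J:=A_K-A_{KJ}A_J^{-1}A_{JK}.\]
Thus $(x^J(z),y^J(z))$ is the unique solution of $z=Ax+y$ with $x$ supported on $J$ and $y$ supported on $K$. For $x\in\C^K$ let
\[G_J(z;x):=\gamma_J\,\e\bigl(\tfrac12z_J\cdot x^J(z)+y^J(z)\cdot x-\tfrac12x^\trans A^Jx\bigr),\qquad\gamma_J:=\frac{\e(-\sig(A_J)/8)}{|\det A_J|^{1/2}},\]
where $\sig$ is the number of positive minus the number of negative eigenvalues. For real arguments, $G_J$ is the Fresnel integral of $G_\emptyset(z;x)=\e(z\cdot x-Q(x))$ over the variables in $J$. Hence
\begin{equation}\label{shift}
G_J(z;c_K+x)=G_\emptyset(z;c)\,G_J(z-Ac;x)\qquad(c\in\R^r).
\end{equation}
We call $\beta\in\R^r$ \emph{generic} if no coordinate of $x^J(\beta)$ or $y^J(\beta)$ vanishes for regular $J$, and if $\beta_J$ is not in the image of $A_J$ for the other $J$.

The next lemma is an explicit case of the decomposition of an integral with boundary into contributions of critical points on the faces (compare \cite{DH}).

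\begin{lemma}\label{lemorthant}
Let $c\in\R^r$ and $z\in\C^r$ with $\im z>0$, and suppose that $\beta:=\re z-Ac$ is generic. Then
\[\int_{x>c}G_\emptyset(z;x)\,dx=\sum_{\substack{J\text{ regular}\\x^J(\beta)>0}}\int_{R_J}G_J(z;x)\,dx,\qquad R_J:=\prod_{j\in K}\bigl(c_j+i\sgn(y^J_j(\beta))\,\R_{>0}\bigr),\]
where the rays are oriented away from $c_j$.
\end{lemma}

\begin{proof}
All integrals converge absolutely, since for $t\in\R^K$
\begin{equation}\label{modulus}
|G_J(z;c_K+it)|=|\gamma_J|\exp\bigl(-2\pi\bigl(\im z\cdot c+\im z_J\cdot x^J(\beta)+y^J(\beta)\cdot t\bigr)\bigr).
\end{equation}

We first assume that all $J$ are regular and use induction on $r$, the case $r=0$ being trivial. Call the zero sets of the linear forms $x^J_j$ and $y^J_j$ walls. We add $a\geq0$ to the last coordinate of $c$, so that $\beta$ moves along a line, and we let $\Delta(a)$ be the difference of the two sides. Both sides are continuous in $\re z$ away from the walls, so we may assume that this line meets no intersection of two distinct walls.

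Away from the walls, the terms with $r\in J$ are locally constant in $a$. The derivative of any other term, and of the left-hand side, is minus the integral over the remaining variables at $x_r=c_r+a$. These are the terms of the lemma in dimension $r-1$, so $\Delta'(a)=0$. By \eqref{modulus} we also have $\Delta(a)\to0$ as $a\to\infty$. It remains to see that the right-hand side does not jump at a wall.

For fixed $J$ the $r$ forms $x^J_j$, $y^J_j$ are linearly independent, so at most one of them vanishes at the crossing. For $j\notin J$ put $J':=J\cup\{j\}$ and $\alpha:=A^J_{jj}=\det A_{J'}/\det A_J$. Then $y^J_j=\alpha x^{J'}_j$, and where this form vanishes, the other forms of $J$ agree with those of $J'$. So the terms which jump come in disjoint pairs $J,J'$. Let $y_j^J$ pass from negative to positive values. The term of $J'$ jumps by $\sgn(\alpha)\int_{R_{J'}}G_{J'}$. In the term of $J$ the $j$th ray is reversed, so it jumps by the integral in which $x_j$ runs upwards over the whole line $c_j+i\R$. Taking these one-sided limits is justified by dominated convergence, because $\int_0^\infty\e(\alpha t^2/2+\xi t)\,dt$ is bounded and continuous on $\im\xi\geq0$. For purely imaginary $p$, Fresnel's formula gives
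\[\int_{i\R}\e(px-\alpha x^2/2)\,dx=-\sgn(\alpha)\,\frac{\e(-\sgn(\alpha)/8)}{|\alpha|^{1/2}}\,\e\Bigl(\frac{p^2}{2\alpha}\Bigr).\]
By \eqref{shift} this says that $\int_{c_j+i\R}G_J\,dx_j=-\sgn(\alpha)G_{J'}$ on $R_{J'}$. So the two jumps cancel, and $\Delta=0$.

For general $A$ we may assume $c=0$, by \eqref{shift}. We replace $A$ by $A+\varepsilon I$. The coordinates of $x^J(\beta)$ and $y^J(\beta)$ become rational functions of $\varepsilon$. None is identically zero, since all $\beta_j\neq0$ (let $\varepsilon\to\infty$). So the first part applies for small $\varepsilon>0$. As $\varepsilon\to0$, the left-hand side and the terms with $J$ regular for $A$ converge to the stated ones. For any other $J$, the vector $\beta_J$ has a non-zero component in $\ker A_J$, so $|x^J(\beta)|\gg1/\varepsilon$. If $x^J(\beta)>0$, then \eqref{modulus} shows that the term is exponentially small in $1/\varepsilon$.
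\end{proof}

For a basic datum, the Weil representation $\rho_A$ of $\Mp_2(\Z)$ is given by the symmetric unitary matrices
\[\rho_A(T)_{\lambda\mu}=\delta_{\lambda\mu}\,\e(Q(\lambda)),\qquad\rho_A(S)_{\lambda\mu}=\frac{\e(-\sig(A)/8)}{|\det A|^{1/2}}\,\e(-B(\lambda,\mu)).\]
It is trivial on $\Gamma(L)$ if $4\det A$ divides $L$ (see \cite[\S1]{shintani} or \cite[\S5]{borcherds}). We set
\[\DD:=\bigl\{\sigma\in\C\bigm||\arg(\sigma-\tfrac18)|<\tfrac{3\pi}4\bigr\},\qquad\KK(X):=\bigl\{\sigma\in\C\bigm|\re\sigma\geq0,\ \tfrac14\leq|\sigma|\leq X\bigr\}.\]
On $\DD$ we have $|\sigma|>\frac1{12}$ and $\re\sqrt\sigma\geq\frac13|\sqrt\sigma|$. On $\KK(X)$ we have $|\arg(\sigma-\frac18)|\leq\frac{2\pi}3$.

\begin{lemma}\label{lemtrans}
Let $(A,\eta,s)$ be a basic datum of rank $r\leq n$ and height at most $N$. For each regular $J$ there is a basic datum $(A_J,\eta_J,s^J)$, with series $\vartheta^J_\mu$, such that
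\begin{equation}\label{trans}
\vartheta_\lambda(u/\tau;-1/\tau)=\sum_{J\text{ regular}}\ \sum_{\mu\in A_J^{-1}\Z^J/\Z^J}h_{J,\lambda,\mu}(u;\tau)\,\vartheta^J_\mu(u;\tau)
\end{equation}
as Laurent series in $u$, for $\tau\in\HH\cap\DD$. The functions $h_{J,\lambda,\mu}$ are holomorphic for $\tau\in\DD$ and $|u|<(N(1+|\tau|))^{-C}$, and are bounded there by $(N(1+|\tau|))^C$. For $J=\{1,\dots,r\}$ we have $s^J=s$ and
\[h_{J,\lambda,\mu}(0;\tau)=\tau^{r/2}\rho_A(S)_{\lambda\mu}.\]
\end{lemma}

\begin{proof}
Since $A$ is invertible, we can choose $c\in\Z^r$ of height at most $C$ such that $\sgn c_j=s_j$ and $Ac$ is generic: we only have to avoid a bounded number of hyperplanes. Put $s^J:=\sgn x^J(Ac)$. For $\mu\in A_J^{-1}\Z^J/\Z^J$ let $y_\mu\in[0,1]^K$ be congruent to $-A_{KJ}\mu$ modulo $\Z^K$. An integral coordinate is represented by 0 if $y^J_j(Ac)<0$, and by 1 if $y_j^J(Ac)>0$. Let
\[\omega:=\sqrt\tau,\qquad\zeta:=\frac{iu\eta}{2\pi\tau},\qquad0<\varepsilon\leq(N(1+|\tau|))^{-C_1},\]
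with a large constant $C_1$. Extending $\mu$ by zeros, we define
\begin{equation}\label{defh}
\begin{split}
h_{J,\lambda,\mu}(u;\tau):={}&\gamma_J\,\omega^r\,\e\bigl(\tfrac\tau2\zeta_J\cdot x^J(\zeta)-B(\lambda,\mu)-y_\mu\cdot\lambda_K\bigr)\\
&\times\int_{\varepsilon c_K+i\R^K}\frac{\e\bigl(\omega(y_\mu+y^J(\zeta))\cdot x-\frac12x^\trans A^Jx\bigr)}{\prod_{j\in K}\bigl(1-\e(\omega x_j-\lambda_j)\bigr)}\,dx.
\end{split}
\end{equation}
The assertions for $J=\{1,\dots,r\}$ are then clear.

We estimate the integrand at $x=\varepsilon c_K+it$ for $\tau\in\DD$. The line $\omega(\varepsilon c_j+i\R)$ has distance at least $\varepsilon|\omega|$ from $\lambda_j+\Z$, since the non-zero elements of this set have absolute value at least $1/|\det A|$. Therefore
\[|1-\e(\omega x_j-\lambda_j)|^{-1}\leq C\varepsilon^{-1}\min\bigl(1,e^{2\pi t_j\re\omega}\bigr).\]
As $A^Jc_K=y^J(Ac)$, the numerator for $u=0$ is at most $Ce^{-2\pi a\cdot t}$, where
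\[a:=(\re\omega)\,y_\mu-\varepsilon\,y^J(Ac).\]
The coordinates of $y_\mu$ and $y^J(Ac)$ lie in $(\det A_J)^{-1}\Z$, so the choice of $y_\mu$ gives $\varepsilon N^{-C}\leq a_j\leq\re\omega-\varepsilon N^{-C}$. The term with $\zeta$ changes $a$ by at most $N^C|u|$. For $|u|<\varepsilon^2$ the integrand is thus at most $C\varepsilon^{-r}\exp(-\varepsilon N^{-C}|t|)$. By Cauchy's theorem the integral does not depend on $\varepsilon$ for $u$ near 0. This proves that $h_{J,\lambda,\mu}$ is holomorphic and bounded as stated.

To prove \eqref{trans} we first take $\tau>0$ and a small $u>0$. Put $g(x):=\e(\zeta\cdot x-Q(x)/\tau)$ for $x>\varepsilon\omega c$, and $g(x):=0$ otherwise. The left-hand side of \eqref{trans} is the sum of $g$ over $\lambda+\Z^r$. The periodization of $g$ is bounded, and it is continuous at $\lambda$, so its Fourier series is Abel summable there:
\[\vartheta_\lambda(u/\tau;-1/\tau)=\lim_{\varrho\uparrow1}\sum_{k\in\Z^r}\varrho^{|k_1|+\dots+|k_r|}\,\e(-k\cdot\lambda)\,\omega^r\int_{x>\varepsilon c}G_\emptyset(\omega(k+\zeta);x)\,dx.\]
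We apply Lemma \ref{lemorthant}, with $\beta=\omega k-\varepsilon Ac$. This vector is generic for every $k$. Indeed, each condition of genericity follows from the non-vanishing of an integral linear form of height at most $N^C$ which is non-zero at $Ac$, and $\varepsilon/\omega$ is small.

Fix $J$ and put $\ell:=A_J^{-1}k_J$, with class $\mu$. The condition $x^J(\beta)>0$ means that $\ell\in O_{s^J}$. As $k_K$ varies, we have $y^J(k)=y_\mu+\nu$ with $\nu$ running through $\Z^K$, and the $j$th ray points upwards exactly if $\nu_j\geq0$. Further,
\begin{gather*}
\e(-k\cdot\lambda)=\e\bigl(-B(\lambda,\mu)-(y_\mu+\nu)\cdot\lambda_K\bigr),\\
\e\bigl(\tfrac\tau2(k+\zeta)_J\cdot x^J(k+\zeta)\bigr)=e^{-u\,\eta_J\cdot\ell}\,q^{Q(\ell)}\,\e\bigl(\tfrac\tau2\zeta_J\cdot x^J(\zeta)\bigr).
\end{gather*}
So $\nu_j$ enters only through the factor $w_j^{\nu_j}$, where $w_j:=\e(\omega x_j-\lambda_j)$. These factors add up to $1/(1-w_j)$ on the upward ray and to $-1/(1-w_j)$ on the downward ray. The two rays therefore combine to the line in \eqref{defh}. By partial summation, the geometric sums with the weights $\varrho^{|k_j|}$ are at most $C/|1-w_j|$, uniformly in $\varrho$ and $\ell$. Dominated convergence now gives \eqref{trans} for real $\tau$.

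For fixed small $u>0$, both sides of \eqref{trans} are continuous on a closed upper half-disc around $\tau=1$ and holomorphic inside. Hence they agree there. By Lemma \ref{lemlaurent} so do their Laurent coefficients in $u$, and these are holomorphic on $\HH\cap\DD$.
\end{proof}

We collect what has been shown. Fix a set of basic data of rank at most $n$ and height at most $N^C$ which is closed under $(A,\eta,s)\mapsto(A_J,\eta_J,s^J)$. Let $\Th$ be the column vector of all the corresponding $\vartheta_{\lambda,l}$ with $-r\leq l\leq n+d$, and give this entry the \emph{weight} $r/2+l$.

A complex row vector $v$ has \emph{weight $\leq w$} if it is supported on the entries of weight at most $w$. Its part of weight exactly $w$ is then denoted by $v^{(w)}$. We write $V_w$ and $V_{<w}$ for the spaces of the series $v\Th$ with $v$ of weight $\leq w$ and $<w$ respectively. Further, $|v|$ is the maximum norm and $a_m(v)$ is the coefficient of $q^m$ in $v\Th$. The entries of $\Th$ need not be linearly independent.

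After replacing $N$ by a fixed power of itself, Lemmas \ref{lemlaurent} and \ref{lemtrans} and Cauchy's estimates give the following, with an integer $W=W(n,d)$.
\begin{enumerate}
\item[(i)] $\Th$ has at most $N$ entries, with weights in $\frac12\Z\cap[-W,W]$. In each entry the exponents $m\geq0$ and the coefficients are rational with a common denominator at most $N$. The coefficient of $q^m$ has absolute value at most $N(1+m)^W$.
\item[(ii)] We have $\Th(\tau+1)=\rho(T)\Th(\tau)$, and $\Th(-1/\tau)=\MM(\tau)\Th(\tau)$ on $\HH\cap\DD$. Here $\rho$ is a direct sum of Weil representations which preserves weights, and the entries of $\MM(\sigma)$ are holomorphic on $\DD$ and bounded by $N(1+|\sigma|)^W$.
\item[(iii)] If $v$ has weight $\leq w$, then so has $\sigma^{-w}v\MM(\sigma)$, and its part of weight $w$ is $v^{(w)}\rho(S)$.
\end{enumerate}

Next we show that in an expression such as $v\MM(\tau)\Th(\tau)$ the two occurrences of $\tau$ can be separated. This uses that the opening of $\DD$ is larger than $\pi$.

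\begin{lemma}\label{lemsep}
Let $m$ run through a set of non-negative real numbers with mutual distances at least $\delta\in(0,1]$. Let $c_m$ be holomorphic on $\DD$ with $|c_m(\sigma)|\leq e^m(1+|\sigma|)^W$, and put $\Phi(\tau):=\sum_mc_m(\tau)q^m$. Let $X\geq\delta^{-100}$ be sufficiently large in terms of $W$. If $|\Phi|\leq e^{-X}$ on the segment from $X/2+i$ to $3X/2+i$, then
\[|c_m(\sigma)|\leq\exp(-X^{1/4})\qquad\text{for all }m\leq X^{1/4}\text{ and }\sigma\in\KK(X/2).\]
In particular, if $\Phi=0$, then all $c_m$ vanish.
\end{lemma}

\begin{proof}
Let $m\leq X^{1/4}$, and first let $|\sigma-X|\leq\frac12$. The integral
\[\frac1{2\pi i}\int_{X/2+i}^{3X/2+i}\Phi(\tau)\,\e(-m\tau)\,\frac{\e(\frac\delta2(\tau-\sigma))-\e(-\frac\delta2(\tau-\sigma))}{\tau-\sigma}\,e^{-(\tau-\sigma)^2/X}\,d\tau\]
is $O(Xe^{2\pi m-X})$. Expanding $\Phi$ gives terms which contain $c_{m'}(\tau)\e(\nu\tau)$, where $\nu=m'-m\pm\delta/2$ and $|\nu|\geq\delta/2$. In each term we move the path to $\im\tau=\sgn(\nu)\delta X/4$, keeping its end points. We cross the pole at $\sigma$ when $\nu<0$. For $m'<m$ the two residues cancel, and $m'=m$ contributes $c_m(\sigma)$.

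On the new horizontal segments we have $|\e(\nu\tau)|=e^{-\pi|\nu|\delta X/2}$, and the Gaussian factor is $O(e^{\delta^2X/16})$. On the vertical segments we have $|\e(\nu\tau)|\leq e^{-2\pi\nu}$, and the Gaussian factor is $O(e^{-3X/16})$. Summing over $m'$ we find
\[|c_m(\sigma)|\leq O\bigl(X^{W+1}\delta^{-1}e^{2\pi m-\delta^2X/8}\bigr)\leq\exp(-X^{0.97})\qquad(|\sigma-X|\leq\tfrac12).\]

For a suitable $c\in(0,1]$ depending on $W$, the function $\varphi(\sigma):=c\,e^{-m}(1+\sigma)^{-W}c_m(\sigma)$ is bounded by 1 on $\DD$. The Green function of $\DD$ with pole $X$ is
\[g(\sigma)=\log\left|\frac{(\sigma-\frac18)^{2/3}+(X-\frac18)^{2/3}}{(\sigma-\frac18)^{2/3}-(X-\frac18)^{2/3}}\right|.\]
It is at most $2\log X$ on the circle $|\sigma-X|=\frac12$. By the maximum principle,
\[\log|\varphi(\sigma)|\leq-\frac{X^{0.97}}{2\log X}\,g(\sigma)\]
outside this circle. On $\KK(X/2)$ we have $g\gg X^{-2/3}$. Since $0.97-\frac23>\frac14$, the estimate follows. For the last assertion let $X\to\infty$.
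\end{proof}

We call a $q$-series \emph{$Y$-small} if all its coefficients with exponent at most $Y$ have absolute value at most $e^{-Y}$. We call a row $v$ $Y$-small if $v\Th$ is.

\begin{lemma}\label{lemsmall}
Let $R\geq1$ and $Y\geq(NR)^C$, with $C$ sufficiently large. Let $\kappa$ run through rational numbers of height at most $N$, and let $v_\kappa$ be rows with $|v_\kappa|\leq e^R$. If $G:=\sum_\kappa q^\kappa v_\kappa\Th$ is $Y$-small, then
\[\sigma^{-w}\sum_\kappa\e(-\kappa/\sigma)\,v_\kappa\MM(\sigma)\]
is $Y^{1/13}$-small for all $\sigma\in\KK(Y^{1/4})$ and $|w|\leq W$.
\end{lemma}

\begin{proof}
Put $c_m(\sigma):=\sum_\kappa\e(-\kappa/\sigma)\,a_m(v_\kappa\MM(\sigma))$. By (ii) we have $G(-1/\tau)=\sum_mc_m(\tau)q^m$. The exponents $m$ have mutual distances at least $N^{-2}$, and on $\DD$
\[|c_m(\sigma)|\leq He^m(1+|\sigma|)^W\qquad\text{with }H:=e^{R+CN}.\]
Let $X:=Y^{1/3}$. On the segment in Lemma \ref{lemsep} we have $\frac1{3X^2}\leq\im(-1/\tau)\leq\frac4{X^2}$. Splitting the series $G$ at the exponent $Y$ gives
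\[|G(-1/\tau)|\leq(NY)^C\bigl(e^{-Y}+e^{R-2X}\bigr)\leq e^{-X}.\]
So Lemma \ref{lemsep} applies to the functions $c_m/H$. It gives $|c_m(\sigma)|\leq H\exp(-Y^{1/12})$ for $m\leq Y^{1/12}$, which is more than we need.
\end{proof}

We can now prove the central case of Theorem \ref{theo1}.

\begin{lemma}\label{lemmain}
If $v\Th\neq0$, then $\ord(v\Th)\leq N^C$.
\end{lemma}

\begin{proof}
For $Y\geq2$, consider the matrix of the coefficients of $\Th$ with exponent at most $Y$. By (i) its rows become integral after multiplication by integers at most $N$, and its non-zero minors lie between $N^{-N}$ and $(NY)^{CN}$ in absolute value. Cramer's rule gives two facts.
\begin{enumerate}
\item[(a)] The rows $v$ of weight $\leq w$ with $\ord(v\Th)\geq Y$ have a basis consisting of integral rows for which $|v|\leq(NY)^{CN}$ and $v\Th$ has integer coefficients.
\item[(b)] For each row $v$ of weight $<w$ there is a row $v'$ of weight $<w$ with $a_m(v')=a_m(v)$ for $m\leq Y$ and $|v'|\leq(NY)^{CN}\max_{m\leq Y}|a_m(v)|$.
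\end{enumerate}

We prove the bound for $V_w$ by induction on $w\in\frac12\Z\cap[-W,W]$, starting from $V_{<-W}=0$. The number of steps is bounded, so $C$ may grow at each step. Assume that the non-zero elements of $V_{<w}$ have order at most $Y_0=N^{C_0}$. Let $M$ be the largest order of a non-zero element of the finite-dimensional space $V_w$. We suppose that $M\geq N^{C_2}$ and derive a contradiction for large $C_2$. We write $M^{o(1)}$ for a quantity bounded by a power of $M$ whose exponent tends to 0 as $C_2\to\infty$, uniformly in $N$. Examples are $N$, $Y_0$ and $\log M$.

By (a) there is a real row $v$ of weight $\leq w$ with $|v|\leq\exp(M^{o(1)})$ such that $F:=v\Th$ has integer coefficients and order $M$. In particular $v$ is $M/2$-small.

\emph{Step 1: a family of small rows.} Let $\KK:=\KK(8\log^2M)$. On rows of weight $\leq w$ we consider the operations
\[v_1\mapsto v_1\rho(T)^a\quad(a\in\Z),\qquad v_1\mapsto\sigma^{-w}v_1\MM(\sigma)\quad(\sigma\in\KK).\]
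By (iii) they act on the part of weight $w$ by $\rho(T)^a$ and $\rho(S)$. Let $\mathcal V$ consist of the rows obtained from $v$ by at most 13 operations, together with their complex conjugates.

We claim that the parts of weight $w$ of the rows in $\mathcal V$ form exactly the orbit $v^{(w)}\rho(\Mp_2(\Z))$. This orbit is stable under conjugation, because $v$ is real and conjugation inverts $\rho(S)$ and $\rho(T)$. So it contains all these parts. Conversely, $\rho$ is trivial on some $\Gamma(L)$. The upper left entry of a matrix in $\SL_2(\Z/L\Z)$ becomes a unit after left multiplication by a power of $T$. A matrix whose lower left entry is a unit has the form $T^{a_2}(ST^{a_3}S^{-1})T^{a_4}$. Hence, modulo $\Gamma(L)$, every element of $\Mp_2(\Z)$ is of the form
\[T^{a_1}ST^{a_2}ST^{a_3}ST^{a_4}S^{2j}\qquad(0\leq j\leq3),\]
and this takes at most 13 operations.

Put $\alpha:=13^{-15}$. By Lemma \ref{lemsmall}, the rows in $\mathcal V$ and their images under one more operation are $M^{2\alpha}$-small. They have norm at most $\exp(M^{o(1)})$.

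\emph{Step 2: approximate modularity.} Let $v_2$ be the image of a row in $\mathcal V$ under one operation. By Step 1 there is a $v_3\in\mathcal V$ with $v_3^{(w)}=v_2^{(w)}$. We apply (b) to $v_2-v_3$ with $Y=Y_0$. By the induction hypothesis, the resulting row $v'$ satisfies $v'\Th=(v_2-v_3)\Th$ exactly, and $|v'|\leq\exp(M^{o(1)}-M^{2\alpha})$. With (i) we obtain
\[|v_2\Th(z)-v_3\Th(z)|\leq\varepsilon:=\exp(-M^\alpha)\qquad\text{for }\im z\geq\tfrac1{4M}.\]
Put $\Psi(z):=\sup_{v_1\in\mathcal V}|v_1\Th(z)|$ for $z\in\HH$, and $\Psi(\overline z):=\Psi(z)$. As $\mathcal V$ is stable under conjugation and $\Th$ has real coefficients, we have $\Psi(-z)=\Psi(z)$. For $|\im z|\geq\frac1{4M}$, property (ii) now gives
\begin{equation}\label{approx}
\Psi(z+a)\leq\Psi(z)+\varepsilon\quad(a\in\Z),\qquad\Psi(1/z)\leq|z|^w(\Psi(z)+\varepsilon)\quad(z\in\KK).
\end{equation}
Since the rows in $\mathcal V$ are $M^{2\alpha}$-small, we also have
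\begin{equation}\label{high}
\Psi(z)\leq\varepsilon\qquad\text{for }|\im z|\geq(\log M)^{-5}.
\end{equation}

\emph{Step 3: continued fractions.} Call an irrational $x=[0;a_1,a_2,\dots]$ \emph{good} if $a_j\leq\log^2M$ for all $j\leq3\log M$. The set where a given $a_j$ exceeds $X$ has measure at most $2/X$, so the good $x$ have measure at least $\frac12$.

Let $x$ be good, with convergents $r_j/t_j$, where $(r_{-1},t_{-1})=(1,0)$ and $(r_0,t_0)=(0,1)$. Put
\[\tau:=x+i/M,\qquad\xi_j:=(-1)^j(t_j\tau-r_j),\qquad z_j:=\xi_j/\xi_{j-1}.\]
Then $z_0=\tau$, $1/z_j=a_{j+1}+z_{j+1}$ and $|\im z_j|=1/(M|\xi_{j-1}|^2)$. Let $k$ be the last index with $t_k\leq\frac12\sqrt M$, so that $k+1\leq3\log M$. For $-1\leq j<k$ we have
\[\frac1{2t_{j+1}}\leq\re\xi_j\leq\frac1{t_{j+1}},\qquad|\im\xi_j|=\frac{t_j}M\leq\frac1{4t_{j+1}}.\]
It follows that $1/z_j\in\KK$ for $0\leq j<k$, and that $|\im z_j|\geq t_j^2/(4M)$ for $0\leq j\leq k$. As $t_k\geq\sqrt M/(4\log^2M)$, the estimate \eqref{high} applies to $z_k$. From \eqref{approx} we get
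\[\Psi(z_j)\leq|z_j|^{-w}\bigl(\Psi(z_{j+1})+2\varepsilon\bigr)\qquad(0\leq j<k).\]
The products $|z_0\cdots z_j|=|\xi_j|$ lie between $M^{-1/2}$ and 2, so $\Psi(\tau)\leq M^C\varepsilon$. Using \eqref{approx} once more, we conclude that
\[|F(x+i/M)|\leq M^C\exp(-M^\alpha)\]
for all real $x$ whose fractional part is good.

\emph{Step 4: the contradiction.} For all real $x$ we have $|F(x+i/M)|\leq\exp(M^{o(1)})$. So the mean of $\log|F(x+i/M)|$ over a period of $F$ is at most $M^{o(1)}-\frac12M^\alpha$. On the other hand, $F$ begins with $a_M(v)q^M$, where $a_M(v)$ is a non-zero integer. By Jensen's formula the mean is at least $\log|a_M(v)|-2\pi\geq-2\pi$. This is impossible for large $C_2$.
\end{proof}

It remains to allow the factors $q^\kappa$.

\begin{lemma}\label{lemshift}
Let $E$ be the set of rational numbers of height at most $N$. If the series $v_\kappa\Th$ $(\kappa\in E)$ are not all zero, then $\sum_{\kappa\in E}q^\kappa v_\kappa\Th$ is non-zero and has order at most $N^C$.
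\end{lemma}

\begin{proof}
Let $M:=N^{C_3}$ with $C_3$ large, and use $M^{o(1)}$ and $\alpha$ as before. Suppose that there are rows $v_\kappa$ of weight $\leq w$, with the $v_\kappa\Th$ not all zero, for which the sum has no term of exponent at most $M$. Take $w$ minimal. As in (a) above, we can choose the rows such that $|v_\kappa|\leq\exp(M^{o(1)})$ and all $v_\kappa\Th$ have integer coefficients. By the minimality of $w$ there is a $\kappa_0$ with $v_{\kappa_0}\Th\notin V_{<w}$.

We apply Lemma \ref{lemsmall} with $\sigma=4N|E|/j$ for $j=1,\dots,|E|$. This gives $M^{1/13}$-small rows whose parts of weight $w$ are
\[\sum_{\kappa\in E}\e\Bigl(-\frac\kappa{4N|E|}\Bigr)^j\,v_\kappa^{(w)}\rho(S).\]
The nodes of this Vandermonde system lie on the unit circle and have mutual distances at least $N^{-C}$. So the inverse matrix has entries at most $\exp(M^{o(1)})$, and there is an $M^{1/14}$-small row whose part of weight $w$ is $v_{\kappa_0}^{(w)}\rho(S)$. We multiply it seven times by $\MM(1)$. By Lemma \ref{lemsmall} and $S^8=1$, the result is an $M^\alpha$-small row $v'$ such that $v'-v_{\kappa_0}$ has weight $<w$.

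Choose a basis of $V_{<w}$ among the entries of $\Th$ and adjoin $v_{\kappa_0}\Th$. By Lemma \ref{lemmain} these series stay linearly independent when truncated at the exponent $N^C$. So their truncated coefficient matrix has a maximal minor of absolute value at least $N^{-N}$. Replacing $v_{\kappa_0}\Th$ by $v'\Th$ does not change this minor, but shows that it is at most $\exp(M^{o(1)}-M^\alpha)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
We form $\Th$ from all basic data of rank at most $n$ and height at most $N^C$. By Lemma \ref{lemreduce} we have
\begin{equation}\label{DF}
DF=\sum_\kappa q^\kappa v_\kappa\Th,
\end{equation}
with $\kappa$ of height at most $N^C$. If $F\neq0$, then the $v_\kappa\Th$ are not all zero. Since $D(0)=1$, Lemma \ref{lemshift} (with a power of $N$ in place of $N$) gives $\ord F=\ord(DF)\leq N^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
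By Lemma \ref{lemreduce}, equation \eqref{DF} holds for a vector $\Th$ which involves at most $C$ different matrices $A$, including their invertible principal submatrices. We put $L:=4\prod_A|\det A|$. Then $L\leq N^C$, and $\rho$ is trivial on $\Gamma(L)$. Let $V$ be the span of the entries of $\Th$, and let $\mathcal M$ be the space of all functions which are modular of weight $k$. The group $\Mp_2(\Z)$ acts on $\mathcal M$ by the slash operator.

Let $G=q^{\kappa_0}F\in\mathcal M$. Replacing $\tau$ by $-1/\tau$ in \eqref{DF} shows that
\[D(\e(-1/\sigma))\,\e(\kappa_0/\sigma)\,\sigma^k\,(G|S)(\tau)=\sum_\kappa\e(-\kappa/\sigma)\,v_\kappa\MM(\sigma)\Th(\tau)\]
holds for $\sigma=\tau$. The factors which depend on $\sigma$ have polynomial growth on $\DD$. The exponents of $q$ are bounded below and have a common denominator, and the coefficient of $q^m$ in $G|S$ is $O(e^m)$. After multiplying by a constant and a power of $q$, we can apply the last assertion of Lemma \ref{lemsep} (with a larger $W$ if necessary). So the equation holds for all $\sigma\in\DD$ and $\tau\in\HH$ independently. Taking $\sigma=i$ gives $G|S\in V$.

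In the same way, every $H=v\Th\in\mathcal M$ satisfies
\begin{equation}\label{slash}
H|S=\sigma^{-k}v\MM(\sigma)\Th\qquad\text{for all }\sigma\in\DD.
\end{equation}
Hence each space $\mathcal M\cap V_w$ is stable under $S$ and $T^{\pm1}$, and so under $\Mp_2(\Z)$. In particular all $G|\gamma$ lie in $V$, so $G$ is holomorphic at the cusps.

Let $H=v\Th\in\mathcal M$, with $v$ of weight $\leq w$ and $H\notin V_{<w}$. Then also $H|S\notin V_{<w}$. By \eqref{slash} and (iii),
\[H|S\equiv\sigma^{w-k}\,v\rho(S)\Th\pmod{V_{<w}}\]
for all $\sigma\in\DD$, which forces $w=k$. Thus $\mathcal M\cap V\subset V_k$ and $\mathcal M\cap V_{<k}=0$. As $G\neq0$, the number $k$ is the weight of an entry of $\Th$, so $k\leq2n+d$.

Now write $G=v\Th$ with $v$ of weight $\leq k$. Applying the last congruence and (ii) repeatedly gives $G|\gamma\equiv v\rho(\gamma)\Th$ modulo $V_{<k}$ for all $\gamma\in\Mp_2(\Z)$. For $\gamma\in\Gamma(L)$ we get $G|\gamma-G\in\mathcal M\cap V_{<k}=0$.
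\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
If $F$ is modular, then by Theorem \ref{theo2} and its invariance under $T$ it lies in $M_k(\Gamma_1(L))$ with $0\leq k\leq2n+d$. So we can take $g=F$.

Conversely, let $g\in M_k(\Gamma_1(L))$, and choose $j\in\{3,4\}$ such that $k':=k+j/2$ is an integer. Then $k'\geq2$. Khuri-Makdisi \cite[Theorem 5.1]{KM} proved that for $L\geq3$ every modular form of integral weight at least 2 on $\Gamma(L)$ is a homogeneous polynomial in the Eisenstein series of weight 1 on $\Gamma(L)$. This applies to $g\theta^j$. After replacing $\tau$ by $L\tau$, each of these Eisenstein series has the form
\[c+\sum_{\ell_1,\ell_2\geq1}\chi(\ell_1,\ell_2)\,q^{\ell_1\ell_2},\]
with $\chi$ periodic modulo $L$. Therefore $\bigl((F-g)\theta^j\bigr)(L\tau)$ lies in $\TT(n+4+2k',d,N^C)$. By Theorem \ref{theo1}, either $F=g$ or $\ord(F-g)\leq N^C$.
\end{proof}

\section{Explicit examples}

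We first show that polynomial growth cannot be avoided, and then illustrate the scope of the results.

\begin{example}\label{exlower}
Let $\Pi$ be given by $x_1\geq N$ and $x_{j+1}\geq Nx_j$ for $1\leq j<n$, and let $P(x)=x_n^2$. The series $\sum_{\ell\in\Pi\cap\Z^n}q^{P(\ell)}$ has height $N$ and order $N^{2n}$. So $C(n,d)\geq2n$ in Theorem \ref{theo1}.
\end{example}

\begin{example}
Let $(\Pi_1,P_1)$ and $(\Pi_2,P_2)$ be as in Definition \ref{defpoly}. By Theorem \ref{theo1}, if
\[\bigl|\{\ell\in\Pi_1\cap\Z^n\mid P_1(\ell)=m\}\bigr|=\bigl|\{\ell\in\Pi_2\cap\Z^n\mid P_2(\ell)=m\}\bigr|\]
holds for all $m\leq N^{C(n,0)}$, then it holds for all $m$. For positive definite forms and $\Pi_1=\Pi_2=\R^n$ this is the classical finite test for the isospectrality of flat tori.
\end{example}

\begin{example}
Consider the series
\begin{gather*}
\sum_{a\geq1,\ b\geq0}(-1)^{a+b}q^{a(3a+1)/2+ab},\qquad\sum_{|b|\leq a}(-1)^{a+b}(1-q^{2a+1})\,q^{a(3a+1)/2-b^2},\\
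\sum_{a\geq0}(-1)^aq^{a(a+1)/2},\qquad\sum_{\substack{a_1>\dots>a_r>0\\b_1,\dots,b_r>0}}f(a,b)\,q^{a_1b_1+\dots+a_rb_r}.
\end{gather*}
The first is the Appell--Lerch sum in Watson's formula for Ramanujan's third order mock theta function $f(q)$. The second is Ramanujan's function $\sigma(q)$, in the form found in \cite{ADH}. The third is a false theta series, and the last is a multiple divisor sum. All are sums of polyhedral theta series after replacing $q$ by $q^2$, and so is $\prod_{j\geq1}(1-q^j)$.

Fix finitely many of these series and their derivatives. Consider a polynomial relation of bounded degree between their values at the arguments $\pm q^j$ with $1\leq j\leq N$, whose coefficients are polynomials in $q$ of degree at most $N$. By Theorem \ref{theo1} the relation is true as soon as it holds up to $q^{N^C}$, with $C$ independent of $N$.
\end{example}

\begin{example}
Let $Q(x)=x_1x_2$ on the open quadrant, so that $\vartheta_0(0;\tau)$ is the divisor series $F(\tau):=\sum_{a,b\geq1}q^{ab}$. Both edges are isotropic, and the only regular sets are $\emptyset$ and $\{1,2\}$. With $c=(1,1)$, Lemma \ref{lemtrans} gives
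\[F(-1/\tau)=\tau F(\tau)+\tau\int_{(\varepsilon+i\R)^2}\frac{\e(-x_1x_2)\,dx_1\,dx_2}{\bigl(\e(-\sqrt\tau\,x_1)-1\bigr)\bigl(\e(-\sqrt\tau\,x_2)-1\bigr)}\]
for small $\varepsilon>0$. Up to normalization, the last term is the period function of the divisor series studied in \cite{BC}. The degenerate faces contribute no terms of their own, because the vertex of the cone has been moved to a generic point.
\end{example}

\begin{thebibliography}{99}

\bibitem{ABMP} S. Alexandrov, S. Banerjee, J. Manschot and B. Pioline, \emph{Indefinite theta series and generalized error functions}, Selecta Math. (N.S.) \textbf{24} (2018), 3927--3972.

\bibitem{ADH} G. E. Andrews, F. J. Dyson and D. Hickerson, \emph{Partitions and indefinite quadratic forms}, Invent. Math. \textbf{91} (1988), 391--407.

\bibitem{BB} K. Banerjee and K. Bringmann, \emph{Proof of a conjecture of Andrews and Bachraoui on a Hecke sum}, arXiv:2605.10300.

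\bibitem{BC} S. Bettin and J. B. Conrey, \emph{Period functions and cotangent sums}, Algebra Number Theory \textbf{7} (2013), 215--242.

\bibitem{borcherds} R. E. Borcherds, \emph{Reflection groups of Lorentzian lattices}, Duke Math. J. \textbf{104} (2000), 319--366.

\bibitem{BN} K. Bringmann and C. Nazaroglu, \emph{A framework for modular properties of false theta functions}, arXiv:1904.05377.

\bibitem{craig} W. Craig, \emph{New types of Sturm bounds via $p$-adic transfer methods}, arXiv:2602.10240.

\bibitem{DH} E. Delabaere and C. J. Howls, \emph{Global asymptotics for multiple integrals with boundaries}, Duke Math. J. \textbf{112} (2002), 199--264.

\bibitem{FK} J. Funke and S. Kudla, \emph{On some incomplete theta integrals}, Compos. Math. \textbf{155} (2019), 1711--1746.

\bibitem{GW} S. Garoufalidis and C. Wheeler, \emph{Modular $q$-holonomic modules}, arXiv:2203.17029.

\bibitem{GaZ} S. Garoufalidis and D. Zagier, \emph{Knots, perturbative series and quantum modularity}, arXiv:2111.06645.

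\bibitem{GZ} L. G\"ottsche and D. Zagier, \emph{Jacobi forms and the structure of Donaldson invariants for 4-manifolds with $b_+=1$}, Selecta Math. (N.S.) \textbf{4} (1998), 69--115.

\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Some problems of Diophantine approximation II}, Acta Math. \textbf{37} (1914), 193--239.

\bibitem{KM} K. Khuri-Makdisi, \emph{Moduli interpretation of Eisenstein series}, Int. J. Number Theory \textbf{8} (2012), 715--748.

\bibitem{murakami} Y. Murakami, \emph{A framework for proving quantum modularity: Application to Witten's asymptotic expansion conjecture}, arXiv:2508.21710.

\bibitem{nazaroglu} C. Nazaroglu, \emph{$r$-tuple error functions and indefinite theta series of higher-depth}, Commun. Number Theory Phys. \textbf{12} (2018), 581--608.

\bibitem{RZ} C. Roehrig and S. Zwegers, \emph{Theta series for quadratic forms of signature $(n-1,1)$ with (spherical) polynomials}, arXiv preprint (2021).

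\bibitem{shintani} T. Shintani, \emph{On construction of holomorphic cusp forms of half integral weight}, Nagoya Math. J. \textbf{58} (1975), 83--126.

\bibitem{sturm} J. Sturm, \emph{On the congruence of modular forms}, Number Theory (New York, 1984--1985), Lecture Notes in Math. \textbf{1240}, Springer, 1987, 275--280.

\bibitem{zwegers} S. Zwegers, \emph{Mock theta functions}, Ph.D. thesis, Utrecht University, 2002.

\end{thebibliography}

\end{document}
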